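\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{definition}{Definition}[section]
\newtheorem{corollary}{Corollary}[section]
\newcommand{\ve}{\varepsilon}
\newcommand{\dbar}{\overline{\partial}}
\newcommand{\Ric}{\mathrm{Ric}}
\newcommand{\Rm}{\mathrm{Rm}}
\newcommand{\Vol}{\mathrm{Vol}}
\newcommand{\Xc}{X_{\mathrm{can}}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cL}{\mathcal{L}}

\begin{document}

\title[Riemannian stability of the K\"ahler-Ricci flow]{Riemannian stability of the K\"ahler-Ricci flow on complex surfaces of general type}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that on a minimal surface of general type, the normalized Ricci flow starting at any Riemannian metric $C^0$ close to a K\"ahler metric exists for all time and converges in the Gromov-Hausdorff sense to a K\"ahler-Einstein orbifold, the canonical model of a small deformation of the surface. No assumption is made on the $(-2)$-curves or on the deformation space. In particular, there are open sets of four-dimensional Ricci flows which form orbifold singularities at infinite time. The main estimate is a {\L}ojasiewicz inequality which holds uniformly as bubbles form.
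\end{abstract}

\maketitle

\section{Introduction}

In dimension three, the work of Hamilton and Perelman describes the long time behavior of the Ricci flow for every initial metric. In dimension four, the main source of comparable results is K\"ahler geometry, where the analytic minimal model program of Song-Tian \cite{SoT} predicts that the flow follows the birational classification and ends at a canonical metric.

Much of this prediction is now a theorem. Let $X$ be a minimal surface of general type. Its canonical model $\Xc$ is obtained by contracting the union $D$ of the $(-2)$-curves to $A$-$D$-$E$ singularities, and it carries a unique orbifold K\"ahler-Einstein metric with $\Ric=-g$ \cite{Kob}. Consider the normalized Ricci flow
\begin{equation}\label{RF}
\partial_t g=-2(\Ric+g).
\end{equation}
For K\"ahler initial data the solution converges smoothly away from $D$ \cite{Ts,TZo}. Guo-Song-Weinkove \cite{GSW}, extending \cite{SW}, proved that it converges to $\Xc$ in the Gromov-Hausdorff sense; see also Tian-Zhang \cite{TZl}. This was extended to all dimensions by Wang \cite{W}, and to semiample canonical bundles by Lee-Tosatti-Zhang \cite{LTZ}. We refer to \cite{JS,LZ} for finite time singularities and to \cite{Su} for the Chern-Ricci flow.

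All of these results take place on a fixed complex manifold. K\"ahler metrics have infinite codimension among Riemannian metrics, so one should ask whether the picture belongs to the Ricci flow itself or only to this very special class of solutions. If $K_X$ is ample, the limit is smooth, and stability under Riemannian perturbations follows from Dai-Wang-Wei \cite{DWW} and Kr\"oncke \cite{Kr}. If $D\neq\emptyset$, the curvature of the K\"ahler flow blows up as $t\to\infty$ and that theory does not apply. Deruelle-Ozuch \cite{DO} constructed finite dimensional families of immortal flows converging to Einstein orbifolds whose self-dual curvature is negative definite. A K\"ahler-Einstein orbifold is a degenerate case in their analysis, since its self-dual curvature has a two-dimensional kernel. The neutral directions correspond to smoothing the singularities, and these may be obstructed \cite{BW}.

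Our main result answers the question for all minimal surfaces of general type.

\begin{theorem}\label{main}
Let $X$ be a minimal surface of general type, $g_0$ a K\"ahler metric on $X$, and $\mathcal V$ a $C^\infty$ neighborhood of the complex structure of $X$. There exists $\eta>0$ such that, for every smooth Riemannian metric $g$ with $\|g-g_0\|_{C^0}<\eta$, the solution $g(t)$ of \eqref{RF} starting at $g$ has the following properties.
\begin{enumerate}
\item[(i)] It exists for all $t\geq0$, with uniformly bounded scalar curvature and diameter.
\item[(ii)] There is an integrable complex structure $J'\in\mathcal V$ such that, as $t\to\infty$, $(X,g(t))$ converges in the Gromov-Hausdorff sense to the canonical model of $(X,J')$ with its K\"ahler-Einstein metric. Up to diffeomorphisms, the convergence is smooth away from the orbifold points.
\end{enumerate}
\end{theorem}

The change of complex structure cannot be avoided, since $g$ may be K\"ahler for a nearby complex structure. On the other hand, there are surfaces all of whose small deformations contain $(-2)$-curves, such as the examples of Catanese \cite{Ca} and the rigid surfaces of Bauer-Pignatelli \cite{BP}. For these we obtain at once:

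\begin{corollary}
Suppose that every small deformation of $X$ contains a $(-2)$-curve. Then the K\"ahler metrics on $X$ lie in a $C^0$ open set of Riemannian metrics for which the flow \eqref{RF} is immortal, has $\sup|\Rm|\to\infty$, and converges to a singular K\"ahler-Einstein orbifold. If $X$ is rigid, the set can be chosen so that the limit is always $\Xc$.
\end{corollary}

The proof has two parts. In Section 2 we evolve a frame of self-dual $2$-forms by the heat equation. Its gradient does not see the anti-self-dual Weyl curvature, which is the part that blows up, and it controls the scalar curvature by the maximum principle. The frame replaces the Ricci potential used in the K\"ahler case \cite{Z}; compare also \cite[Lemma 3.1]{BZ}.

The second part prevents the flow from drifting through the moduli space for infinite time. For this we prove in Section 3 a {\L}ojasiewicz inequality which is uniform as bubbles form. If it failed, the Nijenhuis tensor of a natural almost complex structure would be almost holomorphic. We transplant this tensor to a smooth manifold near $X$, using the simultaneous resolution of the singularities, and contradict the analyticity of the Kuranishi map. The almost complex structure comes from a harmonic self-dual form, a device used extensively by LeBrun. The nearest results that we know for degenerating four-manifolds are those of LeBrun-Ozuch \cite{LO} on positive Einstein metrics, and the inequality of \cite{O2} on Ricci-flat trees, which gives an $o(1)$ gain rather than a power. Neither is used here.

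We do use one recent preprint, at a single point of Section 4: by \cite{O1}, a smooth Ricci flow on a closed four-manifold extends through any finite time up to which its scalar curvature is bounded. We do not treat non-minimal surfaces.

\section{A priori estimates}

Write $M$ for the oriented smooth manifold underlying $X$, and $J_X$ for its complex structure. Put $Z=\Xc$, with K\"ahler-Einstein metric $g_Z$, K\"ahler form $\omega_Z$ and volume $V_0=2\pi^2K_X^2$. We identify the regular part of $Z$ with $M\setminus D$. At each singular point fix a holomorphic chart in $\mathbb C^2/\Gamma$, where $\Gamma\subset SU(2)$, and let $r$ be the Euclidean radius. Let $U_a\subset M$ be the preimage of the union of the sets $\{r<a\}$. Radial parallel transport gives an orthonormal frame $\phi_Z$ of $\Lambda^+Z$ near each singular point, with $|\nabla\phi_Z|=O(r)$. Fix a small $a_0$ with $|\nabla\phi_Z|\leq1/2$ for $r\leq a_0$.

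We normalize the norm on $2$-forms so that K\"ahler forms have length one. For a metric $g$, let $F$ be the curvature of the bundle $\Lambda^+$. It consists of $A=W^++R/12$ and the traceless Ricci tensor, so $|\Ric|\leq C|F|$. Put
$$V=\Vol(M,g),\qquad G=\|\Ric+g\|_{L^2},$$
and let $\rho(x)$ be the largest $a\leq1$ such that $|\Rm|\leq a^{-2}$ on $B(x,a)$.

\begin{definition}
A metric $g$ on $M$ is \emph{$L$-controlled} if
\begin{enumerate}
\item[(a)] $|R|\leq L$ and $V\leq L$;
\item[(b)] $\|f\|_{L^4}^2\leq L\|f\|_{W^{1,2}}^2$ for all functions $f$;
\item[(c)] $\Lambda^+$ has an orthonormal frame $\phi$ over $U_{a_0}$ with $|\nabla\phi|\leq L$.
\end{enumerate}
A flow is $L$-controlled if all its time slices are. We say that $g$ is \emph{$\ve$-close to $Z$} if $\|g-g_Z\|_{C^{[1/\ve]}(M\setminus U_\ve)}+|V-V_0|\leq\ve$. We write $g_i\to Z$ if $g_i$ is $\ve_i$-close to $Z$ with $\ve_i\to0$.
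\end{definition}

The notation $\lesssim$ hides constants which depend on $X$, $L$ and any fixed exponents or orders of differentiation, and $o(1)$ refers to $i\to\infty$. If $g_i\to Z$ then $\Vol(U_a)\lesssim a^4+o(1)$. We first collect some known facts.

\begin{lemma}\label{known}
Let $g(t)$, $t\in[-1,0]$, be an $L$-controlled solution of \eqref{RF}. Then the following hold at $t=0$.
\begin{enumerate}
\item[(i)] $a^4\lesssim\Vol B(x,a)\lesssim a^4$ for $a\leq1$, and the heat kernel from time $t<0$ is $\lesssim|t|^{-2}$.
\item[(ii)] $\|\Rm\|_{L^2}\lesssim1$ and $\Vol\{\rho\leq a\}\lesssim a^4$. Moreover $|\nabla^k\Rm|\lesssim\rho(x)^{-2-k}$ on $B(x,c\rho(x))\times[-c\rho(x)^2,0]$ for a uniform $c>0$.
\item[(iii)] Let $g_i(t)$ be a sequence of such flows and $x_i\in M$. Suppose that $s_i\to0$, or that $s_i=1$ and $\int_{-1}^0G_i^2\,dt\to0$. Then a subsequence of $(M,s_i^{-2}g_i(0),x_i)$ converges to a complete connected Einstein orbifold with finitely many singular points. The convergence is in the pointed Gromov-Hausdorff sense and is smooth away from these points.
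\end{enumerate}
The next statement does not assume that the flow is controlled.
\begin{enumerate}
\item[(iv)] Suppose that $R\geq-L$, that $R\leq L$ at $t=0$, and that $\|f\|^2_{L^q}\leq L\|f\|_{W^{1,2}}^2$ at $t=-1$ for some $q>2$. Then $g(0)$ satisfies {\rm(b)} with a constant depending only on $L$ and $q$.
\end{enumerate}
\end{lemma}

\begin{proof}
Conditions (a) and (b) bound Perelman's entropy from below at bounded scales. Parts (i) and (ii) are then \cite[Section 2, Theorems 1.5 and 1.8]{BZ}, with Shi's estimates. Part (iii) is Bamler's compactness theorem \cite[Theorem 1.4]{Ba}. Indeed the limit is Einstein on its regular part and has finitely many singular points by (ii), and these are orbifold points by \cite{BKN}. In (iv), the hypothesis bounds $\mu(g(-1),\tau)$ from below for $\tau$ in compact subsets of $(0,\infty)$. Perelman's monotonicity then bounds $\mu(g(0),\tau)$ for all $\tau\leq1$, and this gives (b) (see \cite{Ye}).
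\end{proof}

\begin{lemma}\label{Fbound}
If in addition $g(0)$ is sufficiently close to $Z$, then $|\nabla^kF|\lesssim\rho^{-1-\ve-k}$ for all $k$ and all $\ve>0$. Hence $\|F\|_{L^p}\lesssim1$ for every $p<4$.
\end{lemma}

\begin{proof}
We may assume that $B(x,\rho(x))\subset U_{a_0}$. In the frame $\phi$ we have $F=d\Upsilon+\Upsilon\wedge\Upsilon$ with $|\Upsilon|\lesssim1$. After rescaling $B(x,c\rho(x))$ to unit size, the pairing of $F$ with a test section $\psi$ is $\lesssim\rho(x)\|\psi\|_{C^1}$, while all derivatives of $F$ are bounded. Interpolation gives the first assertion, and Lemma \ref{known}(ii) the second.
\end{proof}

\begin{lemma}\label{kahler}
Let $g(t)$ be the solution of \eqref{RF} starting at the K\"ahler metric $g_0$. Then $g(t)\to Z$ as $t\to\infty$, and there exists $L$ such that $g(t)$ is $L$-controlled for all $t\geq1$.
\end{lemma}

\begin{proof}
The convergence is due to \cite{Ts,TZo}. Let $\omega_1\in2\pi c_1(K_X)$ be a multiple of the Fubini-Study form pulled back by a pluricanonical map. Let $dV_1$ be a volume form with Ricci form $-\omega_1$, and put $v=\log(\omega(t)^2/dV_1)$. By \cite{TZo,Z}, the quantities $v$, $|\nabla v|$, $\mathrm{tr}_{\omega(t)}\omega_1$ and $R$ are uniformly bounded. This gives (a). Since $v$ and the K\"ahler classes are bounded, \cite{GPSS} gives a uniform Sobolev inequality with some exponent $q>2$, and (b) follows from Lemma \ref{known}(iv).

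The form $dz^1\wedge dz^2$ pulls back to a nowhere vanishing holomorphic $2$-form $\Omega$ on $U_{a_0}$. The function $\log|\Omega|^2+v$ is locally the pull-back of a fixed smooth function on projective space, so $\log|\Omega|$ has bounded gradient. Hence $\omega(t)$ and the normalized real and imaginary parts of $\Omega$ form a frame satisfying (c).
\end{proof}

The main estimate of this section says that control improves with time.

\begin{proposition}\label{improve}
There exists $L_0$, depending only on $X$, with the following property. Let $g_i(t)$, $t\in[-1,0]$, be smooth solutions of \eqref{RF} with $R\geq-5$. Suppose that they are $L$-controlled for $t<0$ and that $g_i(t)\to Z$ uniformly in $t$. Then $g_i(0)$ is $L_0$-controlled for large $i$.
\end{proposition}

\begin{proof}
Use Uhlenbeck's trick to define $\Box=\partial_t-\Delta$ on $\Lambda^+$. At a time $-\tau$, to be chosen, multiply the frame in (c) by a fixed cutoff function equal to $1$ on $U_{a_0/2}$. Evolve the resulting section $\phi$ of $\mathrm{Hom}(\mathbb R^3,\Lambda^+)$ by $\Box\phi=0$. Then $|\phi|\leq\sqrt3$. Put $Q=\phi^*\phi$ and $w=|\nabla\phi|^2$. In Hamilton's commutation formula \cite{H} the derivatives of curvature cancel, and only the curvature of $\Lambda^+$ remains:
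$$\Box\nabla\phi=F*\nabla\phi+\nabla\phi .$$
The skew part of $\nabla^2\phi$ is $F\phi$. So as long as $|Q-I|\leq1/2$ on $U_{a_0/4}$, we have $|F|\leq C|\nabla^2\phi|+C$ on all of $M$. Since $\Box R=2|\Ric|^2+2R$, it follows that
\begin{equation}\label{mp}
\Box w\leq-|\nabla^2\phi|^2+C(w+1)^2,\qquad \Box R\leq C_1|\nabla^2\phi|^2+C .
\end{equation}
Also $\Box Q=-2\langle\nabla\phi,\nabla\phi\rangle$. Apply the maximum principle to $w$ and to $\chi|Q-I|^2$, where $\chi$ is a fixed cutoff function supported in $U_{a_0/2}$ and equal to $1$ on $U_{a_0/4}$. We find $\tau=\tau(L)>0$ such that, on $[-\tau,0]$, we have $w\lesssim1$ on $M$ and $|Q-I|\leq1/4$ on $U_{a_0/4}$.

Along a subsequence, $\phi$ converges on $(M\setminus D)\times(-\tau,0]$ to a solution $\phi_\infty$ of the heat equation on $Z$ with bounded gradient. It is therefore smooth in the orbifold charts. The group $\Gamma$ acts trivially on $\Lambda^+$ and has no invariant vector, so $\nabla\phi_\infty$ vanishes at the singular points.

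Now let $v$ be either $w$ or $R+4+C_1w$, and let $a<\tau/2$ be small. We have $v\lesssim1$, and $\Box v\lesssim1$ by \eqref{mp}. On $\partial U_a\times[-a,0]$ we have $v\lesssim a^2+o(1)$. The heat kernel bound gives
$$v(\cdot,0)\lesssim a+a^{-2}\Vol(U_a)+o(1)\lesssim a+o(1)\quad\text{on }U_a .$$
Taking $a$ small, we obtain $|R|\leq5$ on $M$ at $t=0$. Orthonormalizing $\phi$ gives a frame on $U_a$ with gradient $\lesssim\sqrt a$. On each component of $U_a\setminus U_{a/2}$ it is within $O(a^{3/2})$ of a constant orthogonal transform of $\phi_Z$. Interpolating between the two gives a frame on $U_{a_0}$ with gradient at most $1$.

Finally, at $t=-1$ we have $\|f\|_{L^3(U_a)}\leq\Vol(U_a)^{1/12}\|f\|_{L^4}\leq\|f\|_{W^{1,2}}$ if $a$ is small. The domains $M\setminus U_a$ satisfy a Sobolev inequality for $g_Z$ with constant independent of $a$. So the hypothesis of Lemma \ref{known}(iv) holds with $q=3$ and a constant independent of $L$. This gives (b).
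\end{proof}

\section{A {\L}ojasiewicz inequality}

In this section we prove the following.

\begin{theorem}\label{loj}
Given $L$, there exist $\ve>0$ and $\theta\in(1/2,1)$ such that the following holds. If $g(t)$, $t\in[-1,0]$, is an $L$-controlled solution of \eqref{RF} and $g=g(0)$ is $\ve$-close to $Z$, then
\begin{equation}\label{lojineq}
|V-V_0|\lesssim\int_M|R+4|+G^{2\theta}.
\end{equation}
Moreover there is a self-dual form $\omega$ of unit length with $\|\nabla\omega\|_{L^2}\lesssim G^\theta$, and $\omega\to\omega_Z$ smoothly on compact subsets of $M\setminus D$ as $g\to Z$.
\end{theorem}

It suffices to prove the estimates for large $i$ along an arbitrary sequence $g=g_i\to Z$, with constants independent of the sequence. We omit the index $i$. Let $\kappa=\kappa^++\kappa^-$ be the harmonic form in the class $2\pi c_1(K_X)$, and put $u=|\kappa^+|$.

\begin{lemma}\label{harm}
We have $u\to1$ uniformly on $M$, $\|\nabla\kappa^+\|_{L^4}\to0$, and $\kappa\to\omega_Z$ smoothly on compact subsets of $M\setminus D$.
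\end{lemma}

\begin{proof}
Cutting off a local potential of $\omega_Z$ gives a uniformly bounded form $\omega_a\in2\pi c_1(K_X)$ which vanishes on $U_a$ and equals $\omega_Z$ outside $U_{2a}$. Since $\|\kappa\|_{L^2}^2\geq\frac12\int\kappa\wedge\kappa=\frac12\int\omega_a\wedge\omega_a$, we have
$$\|\kappa-\omega_a\|_{L^2}^2=\|\omega_a\|_{L^2}^2-\|\kappa\|_{L^2}^2\leq2\|\omega_a^-\|_{L^2}^2\lesssim a^4+o(1).$$
This gives the last assertion. The Weitzenb\"ock formula reads
\begin{equation}\label{weitz}
\Delta\kappa^+=(R/2-2A)\kappa^+ .
\end{equation}
As $F$ is bounded in $L^3$, Moser iteration gives $u\lesssim1$. On each component of $\partial U_a$, $\kappa^+$ is within $O(a)+o(1)$ of $\phi c$ for a constant unit vector $c\in\mathbb R^3$. The Laplacian of $\kappa^+-\phi c$ is $O(|F|)$ plus the divergence of a bounded tensor. By De Giorgi's estimate, the supremum of $|\kappa^+-\phi c|$ on that component of $U_a$ exceeds its boundary supremum by at most $C\Vol(U_a)^{\gamma}$, for a uniform $\gamma>0$. Hence $u\to1$.

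The $\Lambda^+$-valued $1$-form $\xi=\nabla\kappa^+$ satisfies $|d\xi|+|d^*\xi|\lesssim|F|$, and the Bochner formula for such forms involves only $F$ and $\Ric$. With a cutoff function $\chi$ supported in $U_{2a}$ and equal to $1$ on $U_a$, it gives
$$\|\chi\xi\|_{L^4}^2\lesssim\|F\|^2_{L^2(U_{2a})}+\|F\|_{L^2(U_{2a})}\|\chi\xi\|_{L^4}^2+o(1).$$
Since $\|F\|_{L^2(U_{2a})}\lesssim\Vol(U_{2a})^{1/6}$, we conclude that $\|\xi\|_{L^4}\to0$.
\end{proof}

Put $\omega=\kappa^+/u$. Let $J$ be the corresponding orthogonal almost complex structure, $N\in\Lambda^{0,2}\otimes T^{1,0}$ its Nijenhuis tensor, and $K=\Lambda^{2,0}$. The proof above shows that $K$ is trivial over $U_{a_0}$ and agrees with $K_X$ outside $U_a$. The links have no real first cohomology, so $c_1(K)=c_1(K_X)$ in $H^2(M,\mathbb R)$. Write
$$\nabla\omega=2\,\mathrm{Re}(\alpha+\alpha'),\qquad\alpha\in\Lambda^{1,0}\otimes K,\quad\alpha'\in\Lambda^{0,1}\otimes K,\qquad\delta=\|\alpha\|_{L^2}.$$
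The component $\alpha'$ is equivalent to $d\omega=-d\log u\wedge\omega$, and $\alpha$ is equivalent to $N$. More precisely, a section $\sigma$ of $\Lambda^{1,0}\otimes K$ pairs with $N$ to give a $4$-form $\sigma(N)=c_0\langle\sigma,\alpha\rangle dV$, where $c_0\neq0$ is universal.

We will use some standard formulas, valid for any almost complex structure. Let $\nabla$ be a connection preserving $J$, with torsion $T$. The operators $\dbar$ which it defines on $\Lambda^{0,1}\otimes T^{1,0}$ and on $\Lambda^{1,0}\otimes K$ depend on $\nabla$ only through terms linear in $T$. To be definite we define $\dbar$ by a connection whose torsion is a multiple of $N$ \cite[IX.3]{KN}. A small section $\mu$ of $\Lambda^{0,1}\otimes T^{1,0}$ defines an almost complex structure $J_\mu$, with $T^{0,1}$ the graph of $\mu$. Up to identifications of the form $1+O(\mu)$, its Nijenhuis tensor is
\begin{equation}\label{nij}
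\cN(\mu)=N+\dbar\mu+\mu*\nabla\mu+T*P(\mu),
\end{equation}
where $P$ is a polynomial with $P(0)=0$. Integration by parts gives
\begin{equation}\label{ibp}
\Big|\int\sigma(\dbar\mu)\Big|\leq C\int(|\dbar\sigma|+|T||\sigma|)|\mu| .
\end{equation}
For the Hermitian connection induced by the Levi-Civita connection, $|T|\leq C|\nabla\omega|$.

\begin{lemma}\label{struct}
The following estimates hold.
\begin{enumerate}
\item[(i)] $\|\alpha\|_{W^{1,2}}\lesssim\delta+G$ and $\|\dbar\alpha\|_{L^2}+\|\alpha'\|_{W^{1,2}}\lesssim G+\delta^2$.
\item[(ii)] $\alpha=\alpha_1+\alpha_2$, where $\|\alpha_1\|_{L^q}\lesssim\delta+G$ for every $q<\infty$ and $\|\alpha_2\|_{L^4}\lesssim G+\delta^2$.
\item[(iii)] $|V-V_0|\lesssim\int|R+4|+\delta^2+G^2$.
\end{enumerate}
\end{lemma}

\begin{proof}
Put $H=G+\|\nabla\omega\|_{L^4}^2$. The curvature of $K$ is a closed form $\Theta=-\Rm(\omega)+O(|\nabla\omega|^2)$ cohomologous to $\kappa$, and $\|\Theta^-\|_{L^2}\lesssim H$. The two halves of the exact form $\Theta-\kappa$ have the same $L^2$ norm and are orthogonal to $\kappa^\pm$. Hence
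\begin{equation}\label{Aom}
\|A\omega+u\omega\|_{L^2}+\|\kappa^-\|_{L^2}\lesssim H .
\end{equation}
By \eqref{weitz},
\begin{equation}\label{equ}
\Delta u=u\big(|\nabla\omega|^2+R/2-2\langle A\omega,\omega\rangle\big),
\end{equation}
so $\|\Delta u-2u(u-1)\|_{L^2}\lesssim H$. Multiplying by $u-1$ and then using the Bochner formula, with $\Ric$ bounded in $L^3$, we get $\|u-1\|_{W^{2,2}}\lesssim H$. Therefore $\|\alpha'\|_{W^{1,2}}\lesssim H$.

The covariant exterior derivative of $\alpha+\alpha'$ is the $K$-component of $F\omega$. Its $(1,1)$-part involves only the traceless Ricci tensor and the part of $A\omega$ orthogonal to $\omega$. So $\|\dbar\alpha\|_{L^2}\lesssim H$ by \eqref{Aom}. Since $\alpha$ has type $(1,0)$, both $(d\alpha)^-$ and $d^*\alpha$ are $O(|\dbar\alpha|+|\nabla\omega||\alpha|)$. The Bochner formula for $K$-valued $1$-forms, in which $d^*d=2d^*d^-+O(|\Theta|)$, now gives
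\begin{equation}\label{eqalpha}
\nabla^*\nabla\alpha=\mathrm{div}\,E_1+E_2+O(|F||\alpha|),\qquad\|E_1\|_{L^2}+\|E_2\|_{L^{4/3}}\lesssim H .
\end{equation}
Pairing with $\alpha$ and interpolating gives $\|\alpha\|_{W^{1,2}}\lesssim\delta+H$. Since $\|\nabla\omega\|_{L^4}\to0$, it follows that $\|\nabla\omega\|_{L^4}\lesssim\delta+G$ and $H\lesssim G+\delta^2$. This proves (i).

For (ii), solve $(\nabla^*\nabla+1)\alpha_2=\mathrm{div}\,E_1+E_2$, so that $\|\alpha_2\|_{W^{1,2}}\lesssim H$. By Lemma \ref{Fbound}, the $L^p$ norm of $(\nabla^*\nabla+1)\alpha_1$ is $\lesssim\delta+G$ for every $p<2$. The Kato and Sobolev inequalities give the bound for $\alpha_1$.

For (iii), the identity $\int\langle\Theta,\kappa^+\rangle=\int u^2$ gives $\int u(\langle A\omega,\omega\rangle+u)=O(\|\nabla\omega\|_{L^2}^2)$. Integrating \eqref{equ}, we obtain $|\int u(u-1)|\lesssim\int|R+4|+\|\nabla\omega\|_{L^2}^2$. Finally $V_0=\int u^2-\|\kappa^-\|_{L^2}^2$, so
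$$V-V_0=-2\int u(u-1)+\int(u-1)^2+\|\kappa^-\|_{L^2}^2 .\qedhere$$
\end{proof}

It remains to bound $\delta$ by a power of $G$. We need two lemmas from complex geometry. The first concerns the fixed smooth surface $X$, and its norms are taken in a fixed metric.

\begin{lemma}\label{kur}
There exist $\beta_0\in(0,1]$ and $C$ such that, for every almost complex structure $J$ sufficiently close to $J_X$ in $C^\infty$ and every section $\sigma$ of $\Lambda^{1,0}\otimes K$ with $\|\sigma\|_{L^2}\leq1$,
$$\Big|\int_M\sigma(N_J)\Big|\leq C\big(\|N_J\|_{C^2}+\|\dbar\sigma\|_{L^2}\big)^{1+\beta_0}.$$
\end{lemma}

\begin{proof}
Let $e$ be the quantity in parentheses, which we may assume small. After a diffeomorphism near the identity, $J=(J_X)_\mu$ with $\dbar^*\mu=0$; Kuranishi's construction of this gauge \cite{Ku} does not use integrability. On the slice $\{\dbar^*\mu=0\}$, the map $\cN:C^{2,1/2}\to C^{1,1/2}$ is analytic. It is Fredholm because $(0,2)$ is the top degree. So in suitable analytic coordinates $\cN(x,y)=(y,f(x,y))$, where $x$ and $f$ are finite dimensional and $f(0,0)=0$.

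Pairing with $\sigma$ is a bounded linear functional $\ell$ on the target. At the point $(x,y)$ representing $J$ we have $\|\cN\|\leq Ce$. Applying \eqref{nij} and \eqref{ibp} at $J$, with $T=O(N_J)$, also gives $\|\ell\circ d\cN\|\leq Ce$. Let $\xi$ be the restriction of $\ell$ to the second factor. Then
$$\|y\|+|f(x,0)|+|\xi\circ d_xf(x,0)|\leq Ce,\qquad\ell(\cN(x,y))=\xi(f(x,0))+O(e^2).$$
Thus the analytic function $(x,\xi)\mapsto\xi(f(x,0))$, which vanishes on $\{x=0\}$, has gradient $O(e)$ at our point. By the {\L}ojasiewicz gradient inequality \cite{Lo}, its value there is $O(e^{1+\beta_0})$.
\end{proof}

Next we describe the local model at a singular point. Three invariant polynomials $x,y,z$ embed $\mathbb C^2/\Gamma$ as a hypersurface $\{z^2+f(x,y)=0\}$. By Brieskorn and Tjurina (see \cite{Br}), after a finite base change its semiuniversal deformation has a simultaneous resolution $\mathcal Y$. We intersect with a small ball in $\mathbb C^3$ and write $Y_\zeta$ for the fibers. They form a smooth family of strongly pseudoconvex domains, with nowhere vanishing holomorphic $2$-forms $\Omega_\zeta$, and $Y_0\subset X$ is a neighborhood of a connected component of $D$.

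\begin{lemma}\label{fill}
Let $(M_i,J_i)$ be compact almost complex orbifolds with isolated singularities, obtained from $M$ by replacing each component of $U_{a_i}$ by some filling, where $a_i\to0$. Suppose that $J_i\to J_X$ smoothly on compact subsets of $M\setminus D$, and that $J_i$ is integrable inside $\{r=a\}$ for a fixed $a>0$.

Then, for each singular point of $Z$ and all large $i$, there are a domain $P_i\subset M_i$ inside $\{r=a\}$, a parameter $\zeta_i\to0$, and a proper bimeromorphic holomorphic map from the minimal resolution of $P_i$ to $Y_{\zeta_i}$. These maps converge smoothly to the identity on compact subsets of $\overline{Y_0}\setminus D$. Replacing each $P_i$ by $Y_{\zeta_i}$ gives almost complex manifolds $X_i$ converging smoothly to $X$.
\end{lemma}

\begin{proof}
We construct holomorphic functions by the $L^2$ method, in the spirit of \cite{DS}. The region inside $\{r=a\}$ is strongly pseudoconvex. Let $S$ be its Remmert reduction, a normal Stein surface, whose regular part has a complete K\"ahler metric \cite{De}. For small fixed $b$, a regularized maximum of $r^2$ and $b^2/4$, extended as a constant, is plurisubharmonic on $S$ for large $i$. It is uniformly strictly so on $\{r\geq b\}$.

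Let $\chi$ vanish for $r<b$ and equal $1$ for $r>2b$. For $h\in\{1,x,y,z\}$, the $\dbar$ of the form $\chi\,(h\,dz^1\wedge dz^2)^{2,0}$ is supported in $\{r\geq b\}$ and has $L^2$ norm $\lesssim b+o(1)$. The H\"ormander-Demailly estimate for $(2,1)$-forms \cite{De} corrects this form to a holomorphic one, with an $L^2$ error of the same size. Let $b\to0$ slowly, take quotients, and use Hartogs' theorem. We obtain holomorphic maps $S\to\mathbb C^3$ converging to $(x,y,z)$ on compact subsets of $\{0<r<a\}$. By the maximum principle, the fillings are mapped near the origin.

These maps are therefore proper over a fixed polydisc, and their composition with the projection to $(x,y)$ has degree two. So the image is cut out by a Weierstrass polynomial converging to $z^2+f$. It is normal, having isolated singularities, and the map onto it has degree one. By versality, biholomorphisms of a fixed smaller neighborhood, tending to the identity, carry the images to fibers of the semiuniversal deformation. (The neighborhood is uniform: in the usual homotopy proof one divides by the Jacobian ideal on a fixed polydisc.) Any resolution of a normal surface dominates the minimal one, which gives the map to $Y_{\zeta_i}$. The last assertion follows because $Y_{\zeta_i}\to Y_0$ smoothly and the gluing maps converge.
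\end{proof}

We now prove the key estimate.

\begin{proposition}\label{key}
Fix $\beta>0$ with $(1-6\beta)(1+\beta_0)>1$. Then $\delta^{2-\beta}\leq G$ for all large $i$.
\end{proposition}

\begin{proof}
Suppose that $G<\delta^{2-\beta}$ along a subsequence. Note that $\delta\to0$. Put
$$\sigma=\alpha/\delta,\qquad s=\delta^{1-3\beta},\qquad e=\delta^{1-6\beta}.$$
We will construct a pair on the smooth manifold $M$ which violates Lemma \ref{kur}.

\medskip
\noindent\emph{Step 1: pointwise bounds.} By Lemma \ref{struct},
\begin{equation}\label{sig}
\int\sigma(N)=c_0\delta,\qquad\|\sigma\|_{L^4}\lesssim1,\qquad\|\dbar\sigma\|_{L^2}\lesssim\delta^{1-\beta}.
\end{equation}
If $\rho(x)\geq\delta$, parts (i) and (ii) of that lemma show that the $L^4$ average of $\nabla\omega/\delta$ over $B(x,c\rho(x))$ is $\lesssim\rho^{-4/q}+\delta^{1-\beta}/\rho\lesssim\delta^{-\beta}$, for $q$ large. Elliptic regularity for $\kappa^+$ bounds all scale invariant derivatives of this tensor by $C_k\delta^{-2}$. By interpolation,
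\begin{equation}\label{ptw}
\rho^k|\nabla^k\sigma|\lesssim\delta^{-2\beta},\qquad\rho^k|\nabla^{k+1}\omega|\lesssim\delta^{1-2\beta}\qquad\text{on }\{\rho\geq\delta\}.
\end{equation}

\medskip
\noindent\emph{Step 2: removing the bubbles smaller than $s$.} By Lemma \ref{known}, the set $\{\rho\leq s\}$ is covered by boundedly many balls of radius $s$. Passing to a subsequence, we choose finitely many centers, at mutual distances $\gg s$, such that this set lies within $O(s)$ of them. The blow-ups at scale $s$ at these centers converge to orbifolds. On each limit, $\phi$ converges to a parallel frame, and $\omega$ to a parallel form, since $\|\nabla\omega\|_{L^4}\to0$.

Replace the part of $M$ within distance $cs$ of each singular point of a limit by the corresponding ball of that limit, and interpolate $g$ and $\omega$ over an annulus of size $s$. We call the modified regions caps. The result is an almost Hermitian orbifold $(M',g',J',\omega')$. Write $U'_a$ for the modification of $U_a$. The bundle $K$ is still topologically trivial over $U'_{a_0}$. Outside the caps $\rho\gtrsim s$. Put $\rho'=s$ on the caps and $\rho'=\max(\rho,s)$ elsewhere. In orbifold charts, $M'$ has bounded geometry at scale $\rho'$, and $\Vol\{\rho'\leq b\}\lesssim b^4$. By Lemma \ref{Fbound} and \eqref{ptw},
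\begin{equation}\label{caps}
|F'|\lesssim\rho'^{-5/4}+o(1)\,s\rho'^{-3},\qquad|\nabla\omega'|\lesssim\delta^{1-2\beta}+o(1)\,s^2\rho'^{-3},
\end{equation}
with the corresponding scale invariant bounds on all derivatives. The Sobolev inequality passes to $M'$. Indeed, one can split a function by a logarithmic cutoff with gradient small in $L^4$, on annuli around the new singular points where $g'$ is $C^0$ close to $g$.

\medskip
\noindent\emph{Step 3: making the structure integrable near the bubbles.} Let $a$ be small and fixed. Work on $U'_a$, replace $\rho'$ by $\min(\rho',a)$, and put $h=\rho'^{1/2}+s/\rho'$. Let $\|b\|_2$ be the scale invariant $C^{2,1/2}$ norm of a tensor $b$, and $\|f\|_h$ the scale invariant $C^{0,1/2}$ norm of $f$ with weight $\rho'^2/h$. For any metric connection we claim that, with a constant independent of $a$,
\begin{equation}\label{lin}
\|b\|_2\lesssim\|\nabla^*\nabla b\|_h\qquad\text{if }b|_{\partial U'_a}=0 .
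\end{equation}
Here the connection is assumed to have bounded geometry at scale $\rho'$. By the Sobolev inequality, the scalar Dirichlet Green's function is uniformly in weak $L^2$, so its integral over any set $E$ is $\lesssim\Vol(E)^{1/2}$. Summing over the dyadic level sets of $\rho'$ shows that the Green potential of $h\rho'^{-2}$ is bounded. Kato's inequality then bounds $\sup|b|$, and Schauder estimates give \eqref{lin}. The estimate persists if we add to $\nabla^*\nabla$ terms $c_k\nabla^k$, $k\leq2$, where $c_k$ is a small multiple of $h\rho'^{k-2}$ in the scale invariant H\"older norm.

On $\Lambda^{0,2}\otimes T^{1,0}$, the operator $\dbar\dbar^*$ is a constant multiple of $\nabla^*\nabla$ plus lower order terms. The first order coefficient is $O(|\nabla\omega'|)$. The potential is $O(|F'|+|\nabla^2\omega'|+|\nabla\omega'|^2)$, because the curvature enters only through its contraction with the self-dual form $\omega'$. By \eqref{caps} these terms are admissible perturbations if $a$ is small, and so is $T*P(\mu)$ in \eqref{nij}. For $\mu=\dbar^*b$ we also have
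$$|\mu|\lesssim\|b\|_2/s,\qquad\|\mu*\nabla\mu\|_h\lesssim\|b\|_2^2/s,\qquad\|N_{J'}\|_h=o(s).$$
The contraction principle gives a solution of $\cN(\dbar^*b)=0$ with $\|b\|_2=o(s)$. By elliptic regularity,
\begin{equation}\label{mu}
\rho'^k|\nabla^k\mu|\leq o(1)\,s/\rho'\qquad\text{on }U'_{3a/4}.
\end{equation}
Let $\chi$ be a cutoff function supported in $U'_{3a/4}$ and equal to $1$ on $U'_{a/2}$. Put $J_1=J'_{\chi\mu}$, and let $g_1$ be the $J_1$-invariant part of $g'$. Then $J_1$ is integrable on $U'_{a/2}$, and $\|N_{J_1}\|_{C^2}\lesssim s$ on the rest of $M'$.

Let $\chi_0$ vanish on the caps and equal $1$ at distance $s$ from them, with $|\nabla\chi_0|\lesssim1/s$. Let $\sigma_1$ be the projection of $\chi_0\sigma$ to the bundle $\Lambda^{1,0}\otimes K$ of $J_1$. Since $\|\rho'^{-2}\|_{L^2}^2\lesssim|\log s|$, the bounds \eqref{sig}, \eqref{ptw} and \eqref{mu} give
\begin{equation}\label{sig1}
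\|\dbar\sigma_1\|_{L^2}\lesssim\delta^{1-\beta}+\delta^{-2\beta}\big(s+\delta^{1-2\beta}+s\|\rho'^{-2}\|_{L^2}\big)\lesssim e .
\end{equation}
Moreover,
\begin{equation}\label{action}
\int\sigma_1(N_{J_1})=c_0\delta+O(e^2).
\end{equation}
To see this, note that $\mu$ and $N_{J_1}$ are both $O(s)$ on the support of $N_{J_1}$, so the left side is $\int\chi_0\sigma(\cN(\chi\mu))+O(e^2)$. Expand by \eqref{nij}. The term $N$ contributes $c_0\delta+O(\delta s^2)$ by H\"older's inequality. The term $\dbar(\chi\mu)$ contributes $O(e\|\mu\|_{L^2})=O(es)$ by \eqref{ibp}. The remaining terms are bounded by $\delta^{-2\beta}\int(s^2\rho'^{-3}+\delta^{1-2\beta}s\rho'^{-1})\lesssim e^2$.

\medskip
\noindent\emph{Step 4: passing to the simultaneous resolution.} Apply Lemma \ref{fill} to $(M',J_1)$. We work near one singular point of $Z$ and write $P=P_i$ and $Y=Y_{\zeta_i}$. Norms on $P$ are taken in $g_1$, and norms on $Y$ in a smooth family of metrics. We identify $P$ and $Y$ on a fixed collar of the boundary. Let $\chi_1$ be a fixed cutoff function supported in this collar and equal to $1$ near the boundary.

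Pull back $\Omega_{\zeta_i}$ to a holomorphic $2$-form $\Omega$ on $P$. We claim that $|\Omega|\gtrsim1$. Its zero divisor $E$ is compact, and $E^2=K\cdot E=0$ because $K$ is topologically trivial. The intersection form on compact curves is negative definite, so $E=0$. By \eqref{caps} and \eqref{mu}, the Chern Laplacian $\Delta_1$ of $g_1$ is an admissible perturbation in \eqref{lin}. The same bounds show that $\Delta_1\log|\Omega|$, which is a multiple of the Chern scalar curvature, is $O(h\rho'^{-2})$. So $\log|\Omega|$ differs from a $\Delta_1$-harmonic function by a uniformly bounded one, and the claim follows from the maximum principle.

Write $\sigma_1=\hat\sigma\otimes\Omega$ on $P$. Then $\|\dbar\hat\sigma\|_{L^2(P)}\lesssim e$ by \eqref{sig1}. Regard $\xi=\dbar\chi_1\wedge\hat\sigma$ as a form on $Y$. We claim that
\begin{equation}\label{dual}
\Big|\int_Y\lambda\wedge\xi\Big|\lesssim e\,\|\lambda\|_{L^2(Y)}\qquad\text{for every $\dbar$-closed $(1,1)$-form $\lambda$ on $Y$.}
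\end{equation}

The dimension of $H^{1,1}_{\dbar}(Y_0)\cong H^1(Y_0,T^{1,0})$ is the number of $(-2)$-curves in $Y_0$ \cite{BW}. So this space is spanned by the curvature forms $\eta_k$ of finitely many Hermitian line bundles. These bundles extend over $\mathcal Y$, since the singularities are rational. For $\dbar$-closed $\lambda$ in the domain of $\dbar^*$ on $Y$, we have
$$\|\lambda\|_{L^2}\lesssim\|\dbar^*\lambda\|_{L^2}+\textstyle\sum_k|\langle\lambda,\eta_k\rangle_{L^2}| .$$
Otherwise Kohn's subelliptic estimate \cite{FK}, which is uniform in $\zeta$, would produce a nonzero harmonic form on $Y_0$ orthogonal to every $\eta_k$. By duality, every $\dbar$-closed $\lambda$ can be written as $\sum c_k\eta_k+\dbar\gamma$ with $|c|+\|\gamma\|_{L^2}\lesssim\|\lambda\|_{L^2}$. Since $\|\dbar\xi\|_{L^2}\lesssim e$, the exact term satisfies \eqref{dual}. It remains to treat the curvature $\eta$ of one Hermitian line bundle $\cL$ on $\mathcal Y$.

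The pull-back of $\cL$ to the regular part of $P$ extends to an orbifold line bundle $\cL'$. By solving a Dirichlet problem for $\Delta_1$, we find a metric on $\cL'$ with the same boundary values and with primitive curvature $\eta'$. On the collar it is $e^{-v}$ times the original metric. Finitely many fixed holomorphic sections of $\cL$ and $\cL^{-1}$ over $\mathcal Y$ generate these bundles on the collar, and their norms in the new metric satisfy the maximum principle on $P$. Hence $|v|\lesssim1$. By elliptic estimates, $v$ is bounded in $C^2$ on a slightly smaller collar containing the support of $\chi_1$.

On the minimal resolution of $P$, the pull-backs of $\cL$ and $\cL'$ differ by an exceptional $\mathbb Q$-divisor $E'$ orthogonal to $\cL'$, and $E'^2\leq0$. As the boundary terms are bounded, $\int_P\eta'\wedge\eta'\geq\int_Y\eta\wedge\eta-C\geq-C'$. But $\eta'$ is anti-self-dual, so this says that $\|\eta'\|_{L^2(P)}\lesssim1$. By Stokes' theorem on $P$,
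$$\Big|\int\eta'\wedge\xi\Big|=\Big|\int_P(1-\chi_1)\,\eta'\wedge\dbar\hat\sigma\Big|\lesssim e .$$
On the collar $\eta-\eta'$ is a multiple of $\dbar\partial v$, whose pairing with $\xi$ is also $O(e)$. This proves \eqref{dual}.

\medskip
\noindent\emph{Step 5: the contradiction.} The $\dbar$-closed forms in $L^2(Y)$ are exactly the annihilator of the forms $\dbar\gamma$ with $\gamma$ a compactly supported $(1,0)$-form. So \eqref{dual} gives such a $\gamma$ with $\|\xi-\dbar\gamma\|_{L^2}\lesssim e$. By G{\aa}rding's inequality and unique continuation, $\|\gamma\|_{L^2}\lesssim\|\dbar\gamma\|_{L^2}\lesssim1$.

On $X_i$, define $\sigma_2=(\chi_1\hat\sigma-\gamma)\otimes\Omega_{\zeta_i}$ in each $Y$, and $\sigma_2=\sigma_1$ elsewhere. Then $\|\sigma_2\|_{L^2}\lesssim1$ and $\|\dbar\sigma_2\|_{L^2}\lesssim e$. The Nijenhuis tensor of $X_i$ is $N_{J_1}$, and $\sigma_2=\sigma_1$ on its support. Since $X_i\to X$, Lemma \ref{kur} and \eqref{action} give
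$$\delta\lesssim e^{1+\beta_0}=\delta^{(1-6\beta)(1+\beta_0)} .$$
This is impossible for large $i$.
\end{proof}

Theorem \ref{loj} follows from Lemma \ref{harm}, Lemma \ref{struct} and Proposition \ref{key}, with $\theta=1/(2-\beta)$.

\section{Gromov-Hausdorff convergence}

For a solution of \eqref{RF} on $[-2,T)$, define its length by
$$\ell=\sum_{k\geq-1}\Big(\int_{[k,k+1]\cap[-2,T)}G^2\,dt\Big)^{1/2}.$$
Since $\Box(R+4)=2|\Ric+g|^2-2(R+4)$, we have $R+4\geq-m$ with $m(t)=m(-2)e^{-2(t+2)}$, provided this holds at $t=-2$. We take $0<m(-2)\leq1$ and put
$$W=e^mV-V_0 .$$
LeBrun \cite{L} proved that the Yamabe invariant of $M$ is $-4\sqrt{V_0}$. Hence $(1+m/4)^2V\geq V_0$, and so $W\geq0$. Moreover,
\begin{equation}\label{Wdot}
-\frac{dW}{dt}=e^m\Big(\int_M(R+4+m)+mV\Big)\gtrsim\int_M|R+4|+m .
\end{equation}
The next lemma is a discrete {\L}ojasiewicz argument, as in \cite{CM}.

\begin{lemma}\label{length}
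Let $\ve$ be as in Theorem \ref{loj}. Suppose that $T\geq2$ and that the flow is $L$-controlled and $\ve$-close to $Z$ on $[-2,T)$. Then $\ell\lesssim W(-2)^\gamma$ for a uniform $\gamma>0$. If $T=\infty$, then $W\to0$.
\end{lemma}

\begin{proof}
Put $I=\int_M(R+4)$. Then
\begin{equation}\label{Idot}
2G^2=\frac{dI}{dt}+2I+\int_M(R+4)^2\leq\frac{dI}{dt}+C\int_M|R+4| .
\end{equation}
For $k+2<T$, let $d_k=W(k-1)-W(k+2)$. Integrating \eqref{Idot} against a cutoff function of time and using \eqref{Wdot}, we get
$$\int_k^{k+1}\Big(G^2+\int_M|R+4|+m\Big)dt\lesssim d_k .$$
Applying \eqref{lojineq} at a suitable time in $[k,k+1]$ gives $W(k+2)\lesssim d_k^\theta$, and hence $W(k-1)\lesssim d_k^\theta$. With $\gamma_1=1-1/(2\theta)>0$, concavity gives
$$d_k^{1/2}\lesssim d_k\,W(k-1)^{-1/(2\theta)}\lesssim W(k-1)^{\gamma_1}-W(k+2)^{\gamma_1}.$$
The right side telescopes. If $T=\infty$ this proves both assertions. If $T<\infty$, \eqref{Idot} also gives $\int_{T-2}^T(T-t)G^2\,dt\lesssim W(-2)$. Since $G\lesssim1$, the remaining terms of $\ell$ are $\lesssim W(-2)^{1/4}$.
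\end{proof}

We next show that a short flow stays near the orbifold at which it starts. In particular, the bubbles cannot travel into the regular part.

\begin{lemma}\label{drift}
Let $Z'$ be a compact connected Einstein orbifold with isolated singularities. Let $g_i(t)$, $t\in[-2,T_i)$, be $L$-controlled flows with $\ell_i\to0$, whose volumes tend uniformly to $\Vol(Z')$. Suppose that $\psi_i^*g_i(0)\to g_{Z'}$ smoothly, where the $\psi_i$ embed an exhaustion of the regular part of $Z'$ in $M$. Then, uniformly for $t\in[0,T_i)$, we have $\psi_i^*g_i(t)\to g_{Z'}$ smoothly on compact subsets of the regular part, and $(M,g_i(t))\to Z'$ in the Gromov-Hausdorff sense.
\end{lemma}

\begin{proof}
Let $B\subset Z'$ be the complement of small balls around the singular points. Let $b>0$ be the minimum on $B$ of the function $\rho$ of $Z'$, defined using only balls in the regular part. Suppose that $\rho\geq b/4$ on $\psi_i(B)$ for $t\in[0,t_i]$. The tensor $\Ric+g$ satisfies a linear parabolic equation, so Lemma \ref{known}(ii) and interior estimates give
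$$\int_0^{t_i}\|\Ric+g\|_{C^k(\psi_i(B))}\,dt\leq C(k,b)\,\ell_i\to0 .$$
Hence $\psi_i^*g_i(t_i)\to g_{Z'}$ on $B$. By Lemma \ref{known}(iii), a subsequence of $(M,g_i(t_i))$ converges to a compact Einstein orbifold $Z''$, with the same volume as $Z'$, and we obtain a local isometry $B\to Z''$.

Einstein metrics are real analytic in orbifold charts. In such a chart, each removed ball and a shell around it are simply connected. As $Z''$ is complete, the local isometry extends over these balls by analytic continuation (apply \cite[VI.6]{KN} to the orthonormal frame bundles, which are manifolds). The extension is an orbifold covering $Z'\to Z''$, and it is an isometry because the volumes agree. It follows that $\rho\geq b/2$ on $\psi_i(B)$ at time $t_i$, for large $i$.

Since $t_i=0$ is allowed, continuity in $t$ shows that $\rho\geq b/4$ on $\psi_i(B)$ for all $t\in[0,T_i)$. The argument above therefore applies to every sequence of times, and this proves the lemma.
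\end{proof}

We can now prove the main result.

\begin{proof}[Proof of Theorem \ref{main}]
It suffices to show that, for any sequence of smooth metrics converging to $g_0$ in $C^0$, the conclusions hold for all large $i$. By the $C^0$ theory of the Ricci-DeTurck flow \cite{Si,KL} and continuous dependence, the corresponding flows converge smoothly to the K\"ahler flow, up to diffeomorphisms, on each compact time interval in $(0,\infty)$. Translate time by a sequence tending slowly to infinity. By Lemma \ref{kahler}, we obtain flows $g_i(t)$ which are $L$-controlled on $[-2,2]$ and converge to $Z$ uniformly there, and we may take $m_i(-2)\to0$. In particular $W_i(-2)\to0$. We may assume $L>L_0$. Fix $\ve$ as in Theorem \ref{loj}.

Let $T_i\geq2$ be maximal such that $g_i(t)$ is smooth, $L$-controlled and $\ve$-close to $Z$ on $[-2,T_i)$. Lemma \ref{length} gives $\ell_i\to0$, and the volumes tend uniformly to $V_0$ because $0\leq W_i\leq W_i(-2)$. By Lemma \ref{drift}, with $\psi_i$ the inclusion,
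\begin{equation}\label{unif}
g_i(t)\to Z\quad\text{uniformly for }t\in[0,T_i).
\end{equation}
Suppose that $T_i<\infty$ for infinitely many $i$. The scalar curvature is bounded, so the flow extends smoothly beyond $T_i$ by \cite{O1}. For large $i$, the metric $g_i(T_i)$ is $\ve/2$-close to $Z$ by \eqref{unif}, and $L_0$-controlled by Proposition \ref{improve}. This contradicts the maximality of $T_i$. Hence $T_i=\infty$ for large $i$. The diameter is bounded by Lemma \ref{known}(i) and the volume bound, which proves (i).

Fix a large $i$. Since $\ell_i<\infty$, there are times $t_j\to\infty$ with $G(t_j)\to0$ along which the flow converges to an Einstein orbifold $Z_i$, by Lemma \ref{known}(iii). The volume of $Z_i$ is $V_0$, since $W_i\to0$. The lengths of the translated flows $g_i(t_j+\cdot)$ tend to zero as $j\to\infty$. Applying Lemma \ref{drift} with $Z'=Z_i$ shows that $g_i(t)$ converges to $Z_i$ as $t\to\infty$, in the Gromov-Hausdorff sense and smoothly away from the singular points.

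By Theorem \ref{loj}, the forms $\omega$ at the times $t_j$ converge to a parallel form, so $Z_i$ is K\"ahler-Einstein. The frames in (c) converge to Lipschitz frames of $\Lambda^+$ near the singular points of $Z_i$. Hence the orbifold groups act trivially on $\Lambda^+$ and lie in $SU(2)$. Thus $Z_i$ has $A$-$D$-$E$ singularities and ample canonical bundle.

Finally, by \eqref{unif} and the last assertion of Theorem \ref{loj}, the complex orbifolds $Z_i$ satisfy the hypotheses of Lemma \ref{fill}. That lemma gives complex surfaces $X_i$ which are bimeromorphic to $Z_i$ and converge smoothly to $X$. So $Z_i$ is the canonical model of $X_i$, and for large $i$ the complex structure of $X_i$ lies in $\mathcal V$. This proves (ii).
\end{proof}

\end{document}
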